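\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\BA}{\mathbb A}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\CO}{\mathcal O}
\newcommand{\tW}{\tilde W}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\TO}{\mathrm{TO}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Stab}{Stab}
\def\s{\sigma}
\def\g{\gamma}
\def\d{\delta}
\def\l{\lambda}
\def\e{\varepsilon}

\begin{document}

\title{On the size of isogeny classes over finite fields}
\author{Claude}
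\date{Autonomous unpublished manuscript}

\begin{abstract}
Shankar and Tsimerman conjectured a formula for the growth of the number of principally polarized abelian varieties over $\BF_{q^n}$ isogenous to a given one. For every principally polarized abelian variety, we prove the conjectured upper bound for all $n$ and the conjectured formula for all sufficiently divisible $n$. We show that the formula fails in general without the divisibility condition. The estimate at $p$ comes from Deligne--Lusztig reduction, which compares rational points of affine Deligne--Lusztig varieties with affine Springer fibers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Isogeny classes and leaves}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a finite field $\BF_q$ of characteristic $p$. Let $N(A,n)$ be the number of isomorphism classes of principally polarized abelian varieties over $\BF_{q^n}$ that become isogenous to $A$ over $\bar\BF_p$. The isogeny need not respect the polarizations.

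By the work of Oort~\cite{Oo}, the Newton stratum of $A$ in $\mathcal A_g$ is, up to finite morphisms, a product of a central leaf and an isogeny leaf. We denote their dimensions by $c(A)$ and $i(A)$. If $\nu_1\ge\dots\ge\nu_g$ are the $g$ largest slopes of $A$, then
\[
c(A)=\sum_{j=1}^g (g-j+1)(2\nu_j-1),
\]
and $i(A)$ is the dimension of the Rapoport--Zink space of $A$.

In their study of unlikely intersections in characteristic $p$, Shankar and Tsimerman~\cite[Conjecture 3.1]{ST} conjectured the growth rate
\begin{equation}\label{conj}
N(A,n)=q^{\,n\left(\frac12c(A)+i(A)+o(1)\right)}.
\end{equation}
One may ask for \eqref{conj} as $n\to\infty$ without restriction, or only along a set of $n$ of positive density. We settle both forms.

\subsection{Previous results}
For ordinary elliptic curves, \eqref{conj} is a statement about class numbers of imaginary quadratic orders. Shankar and Tsimerman proved the lower bound, for a set of $n$ of positive density, when $A$ is ordinary and geometrically simple. Oswal and Shankar~\cite{OS} obtained a similar lower bound in the almost ordinary case. Fu~\cite{Fu} treated the product of an ordinary and a supersingular elliptic curve. In all these cases $i(A)=0$.

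The size of an isogeny class is expressed by orbital integrals through the work of Kottwitz~\cite{Ko92}; see also Lipnowski--Tsimerman~\cite{LT} and Achter--Altu\u g--Garcia--Gordon~\cite{AAGG}. To deduce \eqref{conj}, one needs estimates at a set of primes $\ell$ that grows with $n$, and at elements that need not be regular. The uniform bound of Cluckers, Gordon and Halupczok~\cite[Appendix B]{ShT} loses a fixed power of $\ell$ at each prime, which is too much for this purpose.

\subsection{Main results}

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:A}
Let $A$ be any principally polarized abelian variety over $\BF_q$. Then
\begin{enumerate}
\item $N(A,n)\le q^{\,n(\frac12c(A)+i(A)+o(1))}$ as $n\to\infty$;
\item there is an integer $n_0\ge1$ such that \eqref{conj} holds as $n\to\infty$ through the multiples of $n_0$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} also covers each Kottwitz--Rapoport stratum at Iwahori level. There $i(A)$ is replaced by the dimension of an affine Deligne--Lusztig variety in the affine flag variety.

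\begin{theorem}[\S\ref{sec:ex}]\label{thm:B}
For every $g\ge3$ there is a principally polarized abelian variety $A$ of dimension $g$ over $\BF_{169}$ with $i(A)=1$ such that
\[
N(A,n)\le 169^{\,n(\frac12c(A)+o(1))}\qquad\text{as } n\to\infty \text{ with } 7\nmid n.
\]
\end{theorem}

Thus the conjecture is true along a set of positive density and false along all $n$. We do not determine the growth of $N(A,n)$ for general $n$ outside $n_0\BZ$.

\subsection{The method}
At $p$ we follow He's work on affine Lusztig varieties~\cite{He}. He applies Deligne--Lusztig reduction simultaneously to ordinary and to Frobenius-twisted conjugation. He then compares the two at minimal length elements, where the discrepancy is an affine Springer fiber. We apply this method to the number of $\BF_Q$-points of an affine Deligne--Lusztig variety $X$, where $Q=q^n$.

The outcome is that the number of points is at most a constant times $Q^{\dim X}$ times the size of certain affine Springer fibers. These fibers belong to the ordinary conjugation action of the Frobenius endomorphism of $A$, viewed in the automorphism group of its isocrystal. Theorem~\ref{thm:B} is a case where the fiber attached to the top-dimensional components has no rational point. Asymptotics of twisted orbital integrals were used earlier by Zhou and Zhu~\cite{ZZ} to count irreducible components.

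Away from $p$ we prove bounds that are uniform in $\ell$ and allow singular elements. The lower bound comes from a regular locus, as does the one in~\cite{He}. The upper bound comes from the moments of the orbital integral, which are volumes of fiber products. The link between such volumes and singularities is due to Aizenbud and Avni~\cite{AA}; see~\cite{CGH} for uniformity in the prime.

\section{Preliminary}

\subsection{Affine Deligne--Lusztig varieties}
Let $G=\mathrm{GSp}_{2g}$ and $H=\mathrm{Sp}_{2g}$. Let $L=W(\bar\BF_p)[1/p]$, with Frobenius $\s$, and let $\BQ_{p^r}=L^{\s^r}$. Put $K=H(\CO_L)$ and let $\CI\subset K$ be the standard Iwahori subgroup. We write $G^1$ for the set of elements with similitude factor $p$. Two elements of $G^1(L)$ with the same Newton polygon are $\s$-conjugate under $H(L)$.

Let $\mu$ be the minuscule coweight with $\mu(p)\in G^1$. Let $\tW^1$ be the coset of the affine Weyl group containing $t^\mu$ in the Iwahori--Weyl group of $G$. For $w\in\tW^1$ choose a representative $\dot w\in G^1(\BQ_p)$. For $\d\in G^1(L)$ set
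\begin{align*}
X_w(\d)&=\{h\CI\in H(L)/\CI;\ h^{-1}\d\s(h)\in\CI\dot w\CI\},\\
X_\mu(\d)&=\{hK\in H(L)/K;\ h^{-1}\d\s(h)\in K\mu(p)K\}.
\end{align*}
The $X_w(\d)$ are the affine Deligne--Lusztig varieties of the inner form of $H$ defined by the length-zero element of $\tW^1$.

The symbol $\star$ stands for $\mu$ or for an element $w\in\tW^1$. If $\d$ has the Newton polygon of $A$, we write $d_\star=\dim X_\star(\d)$. The points of $X_\mu(\d)$ are the self-dual Dieudonn\'e lattices of the isocrystal defined by $\d$, so $d_\mu=i(A)$.

For $\mu$-admissible $w$, the points of $X_w(\d)$ are the self-dual periodic chains of Dieudonn\'e lattices whose position relative to their Frobenius image is $w$. We define $N_w(A,n)$ like $N(A,n)$, but we count abelian varieties together with such a chain through their Dieudonn\'e module. These are the points of the Kottwitz--Rapoport stratum indexed by $w$. We put $N_\mu(A,n)=N(A,n)$.

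\subsection{Types}\label{sec:type}
Let $B$ be an abelian variety of dimension $g$ over $\BF_Q$, where $Q=p^r$, and let $\pi$ be its Frobenius endomorphism. The algebra $F=\BQ[\pi]$ is a product of CM fields and totally real fields, and $\pi\bar\pi=Q$. Let $V$ be the $F$-module of dimension $2g$ over $\BQ$ on which $\pi$ has the characteristic polynomial of $B$. We call the isomorphism class of $(F,V)$ the \emph{type} of $B$. The element $\pi$ is not part of the type.

For each type we make the following choices. The real factors of $F$ occur in $V$ with even multiplicity, so we may fix a symplectic form on $V$ with $\langle zx,y\rangle=\langle x,\bar zy\rangle$ for $z\in F$. We fix a self-dual lattice and identify $G$ with $\mathrm{GSp}(V)$. Let $U\subset H$ be the centralizer of $F$. It is a product of restrictions of scalars of unitary and symplectic groups. Fix invariant volume forms $\omega_H$ and $\omega_U$ over $\BQ$. We use $\omega_U$ to define measures on all inner forms of $U$.

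Let $S\ni 2,p$ be a finite set of primes depending on the type. We enlarge it finitely many times, and call the primes outside $S$ \emph{good}. For good $\ell$, the algebra $\CO_F\otimes\BZ_\ell$ is \'etale and preserves the lattice, and the forms $\omega_H,\omega_U$ are generators over $\BZ_\ell$. The volumes of $H(\BZ_\ell)$ and $U(\BZ_\ell)$ then lie between $2^{-g}$ and $2^g$.

\subsection{The mass formula}\label{sec:mass}
We recall the method of~\cite{Ko92}; see also~\cite{LT}. Let $E=\End(B)\otimes\BQ$. Fix a polarization $\l_0$ of $B$, with Rosati involution $\dagger$. The $\BQ$-polarizations of $B$ are the $\l=\l_0a$ with $a=a^\dagger\in E$ totally positive. We consider them up to $a\sim x^\dagger ax$ for $x\in E^\times$. The unitary group $U_\l$ of $\l$ is an inner form of $U$, compact over $\mathbb R$.

At a prime $v$, the element $\l$ defines a \emph{local class} in $H^1(\BQ_v,U_{\l_0})$. This set classifies the symmetric units of $E\otimes\BQ_v$, and it has at most $2^g$ elements. To a local class we attach a set $\mathcal L_v$.
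\begin{itemize}
\item For $v=\ell\ne p$, it is the set of $\pi$-stable self-dual lattices in $V_\ell B$.
\item For $v=p$, we write the polarized isocrystal as $(V\otimes\BQ_{p^r},\d\s)$ with $\d\in G^1(\BQ_{p^r})$, and put $\mathcal L_p=X_\star(\d)(\BF_Q)$.
\end{itemize}
By Tate's theorem, $U_\l(\BQ_v)$ is the automorphism group of the local object. Set
\[
m_v=\sum_{x\in U_\l(\BQ_v)\backslash\mathcal L_v}\vol(\Stab x)^{-1}.
\]
The measure is $|\omega_U|_v$, divided by $\vol U(\BZ_v)$ if $v$ is good. The number $m_v$ depends only on the local class.

The principally polarized abelian varieties $B'$ isogenous to $B$ over $\BF_Q$ (with a chain if $\star=w$) form the disjoint union over $\l$ of the groupoids $U_\l(\BQ)\backslash\prod'_v\mathcal L_v$. The volume of $U_\l(\BQ)\backslash U_\l(\BA_f)$ depends only on the type, because inner forms have the same Tamagawa number~\cite{Ko88} and the compact groups $U_\l(\mathbb R)$ are isomorphic. Hence
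\begin{equation}\label{mass}
\sum_{B'}\frac1{\#\Aut(B')}=c_0\sum_\l\prod_vm_v(\l),
\end{equation}
where $c_0>0$ depends only on the type. The orders $\#\Aut(B')$ are bounded in terms of $g$. We need two facts from Galois cohomology.
\begin{enumerate}
\item[(a)] \emph{The number of $\l$ with prescribed local classes is bounded in terms of the type.}
\item[(b)] \emph{Let $\ell_0\neq p$ be a prime whose Frobenius element in a normal closure of $F$ is complex conjugation. Prescribe local classes at all primes $v\ne\ell_0$, almost all equal to that of $\l_0$. Then some $\l$ has these local classes.}
\end{enumerate}
In (a), the number is at most $\#\ker^1(\BQ,U)$. For (b), we use~\cite[Proposition 2.6]{Ko86}. The image of $H^1(\BQ,U_{\l_0})$ in $\bigoplus_vH^1(\BQ_v,U_{\l_0})$ is the kernel of the sum map to $(\BZ/2)^k$, where $k$ is the number of CM factors $F_j$ of $F$. Every place of $F_j^+$ above $\ell_0$ is inert in $F_j$, so $H^1(\BQ_{\ell_0},U_{\l_0})$ surjects onto $(\BZ/2)^k$. Finally, a global class that is trivial at infinity is totally positive.

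\subsection{The discriminant}
Let $Z\subset G$ be the group of $z\in\mathrm{Res}_{F/\BQ}\mathbb G_m$ with $z\bar z\in\mathbb G_m$. For an embedding $\tau:F\to\bar\BQ$, let $z_\tau$ be the eigenvalue of $z$ on the eigenspace $V_\tau$. Put
\[
D(z)=\det(1-\Ad z\mid\Lie H/\Lie U).
\]
The eigenvalues of $\Ad z$ on $\Lie H/\Lie U$ are the $z_\tau/z_{\tau'}$ with $\tau\ne\tau'$. Let $Z^{\reg}$ be the locus where $D\neq0$. It contains $\pi$.

Let $D'(\pi)=\prod_{\ell\ne p}|D(\pi)|_\ell^{-1}$, which is a positive integer. Let $D_0(\pi)$ be the product of the factors $1-\pi_\tau/\pi_{\tau'}$ of $D(\pi)$ for which $\pi_\tau/\pi_{\tau'}$ is a $p$-adic unit. The other factors have total $p$-adic absolute value $Q^{c}$, where $c=\langle2\rho,\nu\rangle=c(B)$. The product formula gives
\begin{equation}\label{prod}
D'(\pi)=|D(\pi)|_\infty\cdot Q^{c}\cdot|D_0(\pi)|_p.
\end{equation}
Here $|D(\pi)|_\infty\le2^{\dim H}$ and $|D_0(\pi)|_p\le1$.

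\section{Orbital integrals away from $p$}

\subsection{Statement}
Fix a type. We call $z\in Z(\BQ_\ell)$ \emph{integral} if it is a unit of $\CO_F\otimes\BZ_\ell$. For integral $z\in Z^{\reg}(\BQ_\ell)$, set
\[
O_\ell(z)=\vol\{x\in(H/U)(\BQ_\ell);\ xzx^{-1}\in G(\BZ_\ell)\},
\]
where the volume is taken for $\omega=\omega_H/\omega_U$. The $H(\BQ_\ell)$-orbits on $(H/U)(\BQ_\ell)$ correspond to the local classes. For good $\ell$ this gives
\begin{equation}\label{sum}
\sum_{\text{local classes}}m_\ell=\frac{\vol U(\BZ_\ell)}{\vol H(\BZ_\ell)}\,O_\ell(\pi).
\end{equation}
For $\ell\in S\setminus\{p\}$ the same holds with a different constant factor.

\begin{theorem}\label{thm:ell}
Let $z\in Z^{\reg}(\BQ_\ell)$ be integral.
\begin{enumerate}
\item If $\ell$ is good and $|D(z)|_\ell=1$, then $O_\ell(z)=\vol H(\BZ_\ell)/\vol U(\BZ_\ell)$.
\item For every $\e>0$ there is a constant $C_\e$, independent of $\ell$ and $z$, such that $O_\ell(z)\le C_\e|D(z)|_\ell^{-1/2-\e}$.
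\item If $\ell$ is good, then $O_\ell(z)\ge\frac12|D(z)|_\ell^{-1/2}$.
\end{enumerate}
\end{theorem}

Let $k$ be the valuation of $D(z)$. The discriminant $\prod_{\tau\ne\tau'}(z_\tau-z_{\tau'})$ of $\BZ_\ell[z]$ divides $D(z)^2$. Hence
\begin{equation}\label{cond}
\ell^k(\CO_F\otimes\BZ_\ell)\subset\BZ_\ell[z].
\end{equation}
In part (1), every $z$-stable lattice is therefore a module over the \'etale algebra $\CO_F\otimes\BZ_\ell$. Unimodular skew-hermitian or alternating forms over this algebra are determined by their ranks. So the set defining $O_\ell(z)$ is one $H(\BZ_\ell)$-orbit with stabilizer $U(\BZ_\ell)$, and (1) follows.

\subsection{A simultaneous resolution}\label{sec:res}
In this subsection we work over $\bar\BQ$. The construction is a case of one of Lusztig's~\cite{Lu}.

Let $Z'$ be the closure of $Z^{\reg}$ in $Z$. It is a union of connected components. Let $V_0$ be the sum of the $V_\tau$ with $\tau$ real, and choose one embedding from each pair of complex embeddings. Let
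\[
M=\mathrm{Sp}(V_0)\times\prod_{\tau\text{ chosen}}\mathrm{GL}(V_\tau),
\]
and let $P=MR$ be a parabolic subgroup of $H$ with Levi factor $M$ and unipotent radical $R$.

For real $\tau$ we have $z_\tau^2=z\bar z$. Since $Z^{\reg}\neq\emptyset$, there are at most two real embeddings. If there are two, then their eigenvalues are opposite on all of $Z'$. So every $z\in Z'$ has centralizer $U$ in $M$, and
\[
\mathcal C=\{(z,y);\ z\in Z',\ y\in(\Ad(M)z)R\}\cong Z'\times M/U\times R
\]
is closed in $Z'\times G$. Set $\tilde X=H\times^P\mathcal C$. It is proper over $Z'\times G$, and it is smooth over $Z'$ with irreducible fibers of dimension $d=\dim H/U$.

For $z\in Z^{\reg}$, conjugation by $R$ is simply transitive on $zR$. Hence the part of $\tilde X$ over $Z^{\reg}$ is $Z^{\reg}\times H/U$. It is embedded in $Z^{\reg}\times G$ as a closed subvariety by $(z,x)\mapsto(z,xzx^{-1})$.

\begin{enumerate}
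\item[(a)] \emph{The form $\eta=D\cdot\omega^{\otimes2}$ on $Z^{\reg}\times H/U$ extends to a nowhere vanishing section of the square of the relative canonical bundle of $\tilde X/Z'$.}
\end{enumerate}

Indeed, consider the product of invariant forms on $M/U$ and $R$. The group $P$ acts on it through the determinant of $\Lie R$, and it acts on $\det(\Lie H/\Lie P)$ through the inverse character. We thus obtain an $H$-invariant nowhere vanishing relative volume form $\tilde\omega$ on $\tilde X$.

At the base point of $H/U$, the differential of $H/U\to\tilde X_z$ is the identity on $\Lie H/\Lie P$ and on $\Lie M/\Lie U$, and it is $\Ad z^{-1}-1$ on $\Lie R$. So $\tilde\omega$ is a constant multiple of $\det(1-\Ad z^{-1}\mid\Lie R)\,\omega$. The square of this determinant equals $D(z)$ up to an invertible function on $Z'$, because $\Ad z=-1$ on $\Lie M/\Lie U$. This proves (a).

Note that $\eta$ is defined over $\BQ$, although $\tilde X$ need not be.

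\subsection{Upper bound}
Put $f(z)=|D(z)|_\ell^{1/2}O_\ell(z)$. Fix an invariant volume form $dz$ on $Z$. We first show the following.

\begin{enumerate}
\item[(a)] \emph{For every $m\ge1$ there is a constant $C_m$ such that, for all $\ell$, the integral of $f^m\,|dz|$ over the integral elements of $Z^{\reg}(\BQ_\ell)$ is at most $C_m$.}
\end{enumerate}

Embed $Y=Z^{\reg}\times(H/U)^m$ in $Z\times G^m$, and let $\bar Y$ be its closure. Choose a resolution $Y'\to\bar Y$ over $\BQ$ that is an isomorphism over $Y$. Let $\eta_m$ be the product of $dz^{\otimes2}$ and $m$ copies of $\eta$. It is a bicanonical form on $Y$.

Over $\bar\BQ$, the $m$-fold fiber product of $\tilde X$ over $Z'$ is smooth, and it is proper and birational over $\bar Y$. By \S\ref{sec:res}(a), $\eta_m$ is regular on it. The birational map from $Y'$ to this fiber product is defined in codimension one. Hence $\eta_m$ is regular on $Y'$.

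The integral in (a) is at most the integral of $|\eta_m|^{1/2}$ over the points of $Y'(\BQ_\ell)$ that map to integral points of $Z\times G^m$. This set is compact, so the integral is finite for every $\ell$. For almost all $\ell$, the variety $Y'$ has a smooth model over $\BZ_\ell$, proper over $Z\times G^m$, on which $\eta_m$ is regular. The integral is then at most $\ell^{-\dim Y'}\#Y'(\BF_\ell)$, which is bounded. This proves (a).

Now let $z'\in Z(\BQ_\ell)$ be congruent to $z$ modulo $\ell^{k+1}(\CO_F\otimes\BZ_\ell)$, with $k$ as in \eqref{cond}. Then $|D(z')|_\ell=|D(z)|_\ell$ and $z'\in\BZ_\ell[z]$. Every lattice stable under $z$ is stable under $z'$, so $f(z')\ge f(z)$. These $z'$ form a set of volume at least $C^{-1}\ell^{-(k+1)\dim Z}$, with $C$ independent of $\ell$ and $k$. By (a),
\[
f(z)\le(CC_m)^{1/m}\,\ell^{(k+1)\dim Z/m}.
\]
If $k\ge1$, then $k+1\le2k$, and taking $m$ large gives Theorem~\ref{thm:ell}(2). If $k=0$, the same bound handles the primes in $S$, and part (1) handles the good primes.

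\subsection{Lower bound}
Let $X$ be the normalization of $\bar Y$ for $m=1$. Define the \emph{regular locus} $X^\circ\subset X$ as the open set lying over the pairs $(z,y)$ for which the $H$-conjugacy class of $y$ has the maximal dimension $d$. It is defined over $\BQ$. Let $\tilde X^\circ$ be its preimage in $\tilde X$.

A point of $\tilde X^\circ$ over $z$ lies in an open $H$-orbit of the irreducible variety $\tilde X_z$. There is at most one such orbit, and it maps to the class of $y$ with finite fibers. So $\tilde X^\circ\to X^\circ_{\bar\BQ}$ is finite and birational, and hence an isomorphism.

Moreover, $\tilde X^\circ$ meets every fiber $\tilde X_z$. To see this, let $H_z$ be the centralizer of $z$ in $H$. Then $P\cap H_z$ is a parabolic subgroup of $H_z$ with Levi factor $U$. By Richardson's theorem~\cite{Ri}, some $u\in R\cap H_z$ has a centralizer of dimension $\dim U$ in $H_z$. The class of $zu$ then has dimension $d$.

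Thus $X^\circ\to Z'$ is smooth and surjective with geometrically irreducible fibers, and $\eta$ is nowhere vanishing on $X^\circ$. After enlarging $S$, these properties hold for a model over $\BZ_\ell$ for all good $\ell$, and $X^\circ\to G$ extends to this model. By Hensel's lemma,
\[
f(z)\ge\int_{X^\circ_z(\BZ_\ell)}|\eta|^{1/2}=\ell^{-d}\,\#X^\circ_z(\BF_\ell).
\]
By the Lang--Weil estimate, the right side is at least $\frac12$ after a further enlargement of $S$. This completes the proof of Theorem~\ref{thm:ell}.

\section{Twisted orbital integrals at $p$}

\subsection{Statement}
Let $\d\in G^1(\BQ_{p^r})$ arise from a local class as in \S\ref{sec:mass}. Then $\d\s(\d)\cdots\s^{r-1}(\d)=\pi$. We write $U_\d$ for the $\s$-centralizer of $\d$ in $H(\BQ_{p^r})$, and
\[
\TO_\star(\d,r)=\sum_{x\in U_\d\backslash X_\star(\d)(\BF_Q)}\vol(\Stab x)^{-1}
\]
for the number $m_p$. Recall that $Q=p^r$.

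\begin{theorem}\label{thm:p}
Fix a type, a Newton polygon and $\star$, with $X_\star(\d)\ne\emptyset$.
\begin{enumerate}
\item There is a constant $C$, independent of $r$ and $\d$, such that
\[
\TO_\star(\d,r)\le C\,Q^{d_\star}\,|D_0(\pi)|_p^{-1/2}.
\]
\item Fix $\d\in G^1(\BQ_{p^{r_1}})$, and assume that $\BQ[\pi^n]=\BQ[\pi]$ for all $n\ge1$. Then there are $n_1\ge1$ and $C>0$ such that $\TO_\star(\d,nr_1)\ge C^{-1}p^{nr_1d_\star}$ for all large multiples $n$ of $n_1$.
\end{enumerate}
\end{theorem}

We prove this first for suitable minimal length elements and then reduce the general case to them.

\subsection{Passage to ordinary conjugation}\label{sec:ord}
Let $b\in G^1(\BQ_p)$ have the given Newton polygon, and let $\nu$ be its slope cocharacter. Let $J\subset H(L)$ and $\tilde J\subset G(L)$ be its $\s$-centralizers. Then $b\in\tilde J$, and $\s$ acts on $J$ as $\Ad(b)^{-1}$.

Write $\d=hb\s(h)^{-1}$ with $h\in H(L)$, and identify $X_\star(\d)$ with $X_\star(b)$ by means of $h$. The element $\g=h^{-1}\pi h$ lies in $\tilde J$, and $U_\d$ becomes the centralizer $J_\g$ of $\g$ in $J$. The Frobenius map $\s^r$ of $X_\star(\d)$ becomes
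\[
\Phi=h^{-1}\s^r(h)\,\s^r=\g^{-1}b^r\s^r.
\]

Let $\CK\subset J$ be a $\s$-stable compact open subgroup. We have $\Phi(j\CK)=\g^{-1}jb^r\CK$. So the fixed points of $\Phi$ on $J/\CK$ are
\[
\mathrm{Spr}_\CK(\g)=\{j\CK\in J/\CK;\ j^{-1}\g j\in b^r\CK\}.
\]
When $\CK$ is parahoric, this is the set of rational points of an affine Springer fiber for $\tilde J$.

\begin{lemma}\label{lem:spr}
There is a constant $C$, independent of $r$ and $\d$, such that
\[
\sum_{x\in J_\g\backslash\mathrm{Spr}_\CK(\g)}\vol(\Stab x)^{-1}\le C\,|D_0(\pi)|_p^{-1/2}.
\]
\end{lemma}

\begin{proof}
Up to a fixed constant, the sum is the orbital integral at $\g$ of the characteristic function of $b^r\CK$.

If $r_0\nu$ is integral, then $z_0=(r_0\nu)(p)$ is central in $\tilde J$. The element $b^{r_0}z_0^{-1}\in J$ has unit eigenvalues, so some power of it lies in $\CK$. After enlarging $r_0$, we have $b^{r_0}\CK=z_0\CK$. Multiplying $\g$ by a power of $z_0$, we may therefore replace $b^r\CK$ by one of finitely many cosets. All of them lie in one compact open subset of $\tilde J$.

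The $J$-orbit of $\g$ is open in its $\tilde J$-orbit. We now apply the theorem of Kottwitz~\cite[Appendix A]{ShT}. It says that the orbital integrals of a fixed test function on a $p$-adic reductive group, multiplied by the square root of the absolute value of the Weyl discriminant, are bounded on the set of all semisimple elements. The Weyl discriminant of $\g$ in $\tilde J$ is $D_0(\pi)$. The choice of measures affects only the constant, since for a fixed type only finitely many centralizers with measures occur.
\end{proof}

\subsection{Base case}
We use the notation $w\to w'$ when $w'$ is obtained from $w$ by successive conjugations by simple reflections, none of which increases the length. The following facts are in~\cite[Propositions 2.4 and 2.7]{HN} and~\cite[\S3 and the proof of Theorem 4.8]{He14}; see~\cite{HZZ} for mixed characteristic.

\begin{enumerate}
\item[(a)] \emph{For every $w\in\tW^1$ we have $w\to ux$ with $u,x$ as follows. There is a set $\Theta$ of simple reflections generating a finite group $W_\Theta$ containing $u$. The element $x$ is straight, is minimal in $W_\Theta x$, and normalizes $\Theta$.}
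\item[(b)] \emph{$X_{ux}(\d)$ is empty unless $\d$ is $\s$-conjugate to $b=\dot x$. Let $\CP\subset H(L)$ be the standard parahoric subgroup of type $\Theta$ and put $\CK=J\cap\CP$. Then
\[
X_{ux}(b)=\bigsqcup_{j\in J/\CK}jY,
\]
where $Y=X_{ux}(b)\cap\CP/\CI$ is a classical Deligne--Lusztig variety of dimension $\ell(u)$.}
\end{enumerate}

We prove Theorem~\ref{thm:p} for $\star=ux$. Here $d_\star=\ell(u)$.

The variety $Y$ is $\s$-stable. So $\Phi$ preserves $jY$ exactly when $j\CK\in\mathrm{Spr}_\CK(\g)$. In that case $\Phi$ acts on $jY\cong Y$ as $k_j\s^r$, where $k_j=j^{-1}\g^{-1}jb^r\in\CK$. Therefore
\begin{equation}\label{base}
\TO_{ux}(\d,r)=\sum_{j\in J_\g\backslash\mathrm{Spr}_\CK(\g)}\frac{\#Y^{k_j\s^r}}{\vol(J_\g\cap j\CK j^{-1})}.
\end{equation}

The group $\CK$ acts on $Y$ through a finite quotient, so $k_j\s^r$ is the Frobenius map of an $\BF_Q$-form of $Y$. By the trace formula and Deligne's bound,
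\[
\#Y^{k_j\s^r}\le Q^{\ell(u)}\sum_i\dim H^i_c(Y).
\]
Part (1) now follows from Lemma~\ref{lem:spr}.

In part (2), the element $h$ and the group $J_\g$ do not depend on $n$. If $r=nr_1$ is sufficiently divisible, then $k_1=h^{-1}\s^r(h)$ is as close to $1$ as we wish. It then lies in $\CK$ and acts trivially on $Y$. We may also assume that the irreducible components of $Y$ are defined over $\BF_Q$. The term $j=1$ of \eqref{base} is $\#Y(\BF_Q)/\vol(J_\g\cap\CK)$, and the Lang--Weil estimate gives (2).

\subsection{Reduction procedure}
Let $s$ be a simple reflection. We write $\TO_w$ for $\TO_w(\d,r)$, and we set $\dim\emptyset=-\infty$.

\begin{enumerate}
\item[(a)] \emph{If $\ell(sws)=\ell(w)$, then $d_w=d_{sws}$ and $\TO_w=\TO_{sws}$.}
\item[(b)] \emph{If $\ell(sws)=\ell(w)-2$, then}
\[
d_w=1+\max\{d_{sw},d_{sws}\},\qquad\TO_w=(Q-1)\TO_{sw}+Q\,\TO_{sws}.
\]
\end{enumerate}

The statements on dimensions are the usual Deligne--Lusztig reduction~\cite[Proposition 3.3.1]{HZZ}. For the point counts, extend $T_w\mapsto\TO_w$ linearly to the span of the $T_w$, $w\in\tW^1$, in the Iwahori--Hecke algebra with parameter $Q$. Write $\mathrm{pos}$ for the relative position of two rational lattice chains. Then $\TO(T_sT_v)$ is the weighted number of pairs $(y,y')$ with
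\[
\mathrm{pos}(y,y')=s,\qquad\mathrm{pos}(y',\d\s y)=v.
\]
Similarly, $\TO(T_vT_s)$ is the weighted number of pairs $(y',y'')$ with
\[
\mathrm{pos}(y',y'')=v,\qquad\mathrm{pos}(y'',\d\s y')=s.
\]
The substitution $y''=\d\s y$ is a $U_\d$-equivariant bijection between the two sets. Hence $\TO(T_sT_v)=\TO(T_vT_s)$, which gives (a). In (b) we have $T_w=T_sT_{sws}T_s$, so the formula follows from $T_s^2=(Q-1)T_s+Q$.

We prove Theorem~\ref{thm:p} for $\star=w$ by induction on $\ell(w)$. Follow a sequence $w\to ux$. If the length never drops, then (a) reduces the claim to the base case. Otherwise, by (a), we may assume that $\ell(sws)=\ell(w)-2$ for some $s$. The upper bounds for $sw$ and $sws$ give the upper bound for $w$, by (b). For the lower bound, keep the term in (b) whose dimension is $d_w-1$.

Finally let $\star=\mu$. The preimage of $X_\mu(\d)$ in $H(L)/\CI$ is the union of the $X_w(\d)$ with $w\in W_0t^\mu W_0$, where $W_0$ is the finite Weyl group. The fibers are copies of the flag variety $\mathcal B$ of $H$, which has dimension $g^2$. Thus
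\[
d_\mu=\max_wd_w-g^2,\qquad\#\mathcal B(\BF_Q)\cdot\TO_\mu=\sum_w\TO_w.
\]
Since $Q^{g^2}\le\#\mathcal B(\BF_Q)\le\#W_0\cdot Q^{g^2}$, Theorem~\ref{thm:p} holds for $\mu$ as well.

\section{The size of an isogeny class}

\begin{theorem}\label{thm:main}
Let $A$ be a principally polarized abelian variety over $\BF_q$. Let $\star$ be $\mu$ or a $\mu$-admissible element. If the variety $X_\star$ attached to the Newton polygon of $A$ is empty, then $N_\star(A,n)=0$. Otherwise,
\begin{enumerate}
\item $N_\star(A,n)\le q^{\,n(\frac12c(A)+d_\star+o(1))}$ as $n\to\infty$;
\item equality holds as $n\to\infty$ through the multiples of some integer $n_0$.
\end{enumerate}
\end{theorem}

The first assertion is clear. Write $Q=q^n$ and $c=c(A)$. Let $\varpi(m)$ be the number of primes dividing $m$. By \eqref{prod}, $D'(\pi)\le 2^{\dim H}Q^c$. Hence $\varpi(D'(\pi))=O(n/\log n)$, and so
\begin{equation}\label{few}
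C^{\varpi(D'(\pi))}=Q^{o(1)}\quad\text{for every constant }C>0.
\end{equation}

\subsection{Upper bound}\label{sec:up}
Let $B$ be an abelian variety over $\BF_Q$ that is geometrically isogenous to $A$. Each eigenvalue of its Frobenius $\pi$ has the form $\zeta a^n$, where $a$ is a Frobenius eigenvalue of $A$ and $\zeta$ is a root of unity. The degree of $\zeta$ is at most $(2g)^2$, so there are only finitely many possible $\zeta$.

By Tate's theorem, the number of $\BF_Q$-isogeny classes of such $B$ is bounded independently of $n$. All the eigenvalues lie in a fixed number field, so only finitely many types occur as $n$ varies. It is therefore enough to bound \eqref{mass} for a fixed type.

By \S\ref{sec:mass}(a), the right side of \eqref{mass} is at most a constant times
\[
\prod_v\ \sum_{\text{local classes}}m_v.
\]
By \eqref{sum} and Theorem~\ref{thm:ell}(1), the factor at a good prime not dividing $D'(\pi)$ is $1$. We bound the other factors by Theorem~\ref{thm:ell}(2) and Theorem~\ref{thm:p}(1). For every $\e>0$, the product is at most
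\[
C^{1+\varpi(D'(\pi))}\cdot D'(\pi)^{1/2+\e}\cdot Q^{d_\star}\,|D_0(\pi)|_p^{-1/2},
\]
where $C$ depends on $\e$. By \eqref{prod}, the factor $|D_0(\pi)|_p^{-1/2}$ cancels. By \eqref{few}, the result is at most $Q^{c/2+d_\star+c\e+o(1)}$. This proves (1).

\subsection{Lower bound}
Replacing $q$ by a power, we may assume that no quotient of two distinct Frobenius eigenvalues of $A$ is a root of unity. Let $\pi_1$ be the Frobenius of $A$. We take $B=A_{\BF_Q}$, so that $\pi=\pi_1^n$, and we let $\l_0$ be the principal polarization of $A$. The type, the algebra $E$ and the sets of local classes do not depend on $n$.

Choose a prime $\ell_0$ as in \S\ref{sec:mass}(b) and add it to $S$. For each of the finitely many local classes at $\ell_0$, choose a self-dual lattice in $V_{\ell_0}A$. Some power of $\pi_1$ preserves all these lattices. Hence, for $n$ sufficiently divisible, $m_{\ell_0}\ge C^{-1}$ for \emph{every} local class, with $C$ independent of $n$.

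At the other primes we choose the local classes as follows.
\begin{itemize}
\item At $p$ we take the class of $\l_0$. By Theorem~\ref{thm:p}(2), $m_p\ge C^{-1}Q^{d_\star}$ for $n$ large and sufficiently divisible.
\item At $\ell\in S\setminus\{p,\ell_0\}$ we take the class of $\l_0$. The lattice $T_\ell A$ shows that $m_\ell\ge C^{-1}$.
\item At a good prime $\ell\nmid D'(\pi)$ we take the class of $\l_0$. It has $m_\ell\ne0$ because of $T_\ell A$. By Theorem~\ref{thm:ell}(1) and its proof, $m_\ell=1$.
\item At a good prime $\ell\mid D'(\pi)$ we take a class for which $m_\ell$ is largest. By \eqref{sum} and Theorem~\ref{thm:ell}(3), $m_\ell\ge C^{-1}|D(\pi)|_\ell^{-1/2}$.
\end{itemize}
By \S\ref{sec:mass}(b), some $\l$ has these local classes. Its term in \eqref{mass} gives
\[
N_\star(A,n)\ge C^{-1-\varpi(D'(\pi))}\,Q^{d_\star}\prod_{\ell\notin S}|D(\pi)|_\ell^{-1/2}.
\]

Now $D(\pi)$ is a product of factors $1-a^n$, where $a$ runs over fixed algebraic numbers that are not roots of unity. If $a$ is a unit at a fixed finite place, then the logarithm shows that $|1-a^n|\ge n^{-O(1)}$ at that place for $n\ge2$. At an archimedean place we have $|a|=1$, and the same bound holds by Baker's theorem~\cite[Chapter 3]{Ba}. By \eqref{prod},
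\[
\prod_{\ell\notin S}|D(\pi)|_\ell^{-1}\ge Q^c\,n^{-O(1)}.
\]
Together with \eqref{few}, this proves (2). Theorem~\ref{thm:A} is the case $\star=\mu$.

\subsection{An explicit example}\label{sec:ex}
We prove Theorem~\ref{thm:B}. Let $p=13$ and $q=169$. The polynomial $y^2-y-39$ is irreducible and has two real roots in $(-26,26)$. Substituting $y=x+q/x$ gives the irreducible Weil polynomial
\[
x^4-x^3+299x^2-169x+169^2.
\]
Over $\BZ_{13}$, the roots of $y^2-y-39$ are a unit congruent to $1$ and an element $13t$ with $t\equiv-3\pmod{13}$. So the quartic has slopes $0,\frac12,\frac12,1$. Its roots of slope $\frac12$ are $13u^{\pm1}$, where $u+u^{-1}=t$.

Since $-3$ is a root of $y^3+y^2-2y-1$ modulo $13$, the reduction of $u$ has order $7$. In particular $[\BQ_{13}(u):\BQ_{13}]=2$, and all the Honda--Tate invariants vanish. The quartic is therefore the characteristic polynomial of an abelian surface $A_1$ over $\BF_q$.

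By~\cite{HMNR}, an isogeny class with polynomial $x^4+a_1x^3+a_2x^2+a_1qx+q^2$ contains a principally polarized surface whenever $a_1^2-a_2\ne q$. So we may take $A_1$ principally polarized. Set
\[
A=A_1\times E_{\mathrm{ss}}\times E_{\mathrm{ord}}^{g-3},
\]
where $E_{\mathrm{ss}}$ is a supersingular and $E_{\mathrm{ord}}$ an ordinary elliptic curve over $\BF_q$. The local-local part of $A[p^\infty]$ is supersingular of dimension $2$, so $i(A)=1$.

\begin{enumerate}
\item[(a)] \emph{Suppose that $7\nmid n$. Let $B$ be a principally polarized abelian variety over $\BF_{q^n}$ that is geometrically isogenous to $A$. Then the local-local part of $B[p^\infty]$ is superspecial.}
\end{enumerate}

Let $\mathsf M$ be the Dieudonn\'e module of this part, with operators $\mathsf F$ and $\mathsf V$. Put $\theta=\pi/13^n$. The eigenvalues of $\theta$ on $\mathsf M[1/p]$ have the form $(\zeta u^n)^{\pm1}$ and $(\zeta')^{\pm1}$, with $\zeta,\zeta'$ roots of unity.

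The eigenvalues of $\pi$ that come from $E_{\mathrm{ss}}$ form a Galois-stable set of size two, so $\zeta'$ has degree at most $2$. Those that come from $A_1$ are the roots of a rational quartic and are permuted by $x\mapsto q^n/x$. They therefore lie in a Galois extension of $\BQ$ whose degree is a power of $2$, and so does $u$. Hence $\zeta$ and $\zeta'$ have order prime to $7$. Thus, modulo $p$, two eigenvalues of $\theta$ have order divisible by $7$ and the other two do not.

Suppose that $\mathsf M$ is not superspecial. Then $\Lambda=\mathsf F^{-1}\mathsf M\cap\mathsf V^{-1}\mathsf M$ is superspecial and its dual is $\mathsf F\Lambda$; see~\cite[\S9.2]{LO}. So $\mathsf F^2\Lambda=p\Lambda$, and $\theta=(\mathsf F^2/p)^n$ preserves $\Lambda$ and $\mathsf F\Lambda$.

The form $p\langle\ ,\ \rangle$ induces a $\theta$-invariant symplectic form on the plane $\Lambda/\mathsf F\Lambda$. The eigenvalues of $\theta$ on this plane are therefore $\alpha$ and $\alpha^{-1}$ for some $\alpha\in\bar\BF_p^\times$. The map $\mathsf F:\Lambda/\mathsf F\Lambda\to\mathsf F\Lambda/p\Lambda$ is a $\s$-linear bijection that commutes with $\theta$. So the eigenvalues on the target are $\alpha^{p}$ and $\alpha^{-p}$. All four eigenvalues then have the same order, which is a contradiction. This proves (a).

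Over $\bar\BF_p$, a principally polarized $p$-divisible group with superspecial local-local part is determined by its dimension and $p$-rank; see~\cite[\S6.1]{LO}. Let $b\in G^1(\BQ_p)$ be the Frobenius of a product of $g-2$ ordinary and two supersingular elliptic curves over $\BF_p$.

The proof of (a) applies to every local class at $p$, since it uses only the eigenvalues of $\pi$ and a self-dual Dieudonn\'e lattice. So, for $7\nmid n$, every $\BF_{q^n}$-point of $X_\mu(\d)$ lies in the single orbit $J/\CK$, where $\CK=J\cap K$. Lemma~\ref{lem:spr} then gives
\[
m_p\le C\,|D_0(\pi)|_p^{-1/2}.
\]
Using this bound in \S\ref{sec:up} in place of Theorem~\ref{thm:p}(1), we obtain $N(A,n)\le q^{\,n(\frac12c(A)+o(1))}$. This proves Theorem~\ref{thm:B}.

For $g=3$ we have $c(A)=3$. The exponent is $\frac52$ for sufficiently divisible $n$, and it is at most $\frac32$ when $7\nmid n$.

\end{document}
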